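\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{convention}{Convention}
\newtheoremstyle{maintheorem}{}{}{\itshape}{}{\bfseries}{}{.5em}{#1 \thmnote{#3}.}
\theoremstyle{maintheorem}
\newtheorem*{mainthm}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Ab}{\overline A}
\newcommand{\Out}{\mathrm{Out}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Nielsen Realisation by Minimal Discs]{Nielsen Realisation by Minimal Discs: Isolated Flats and a Counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We extend the CAT(0) Nielsen realisation theorem of Hensel--Kielak from limit groups to all CAT(0) groups with isolated flats. In particular, every finite extension of a hyperbolic CAT(0) group is CAT(0). This follows from a relative theorem, which reduces the problem for a relatively hyperbolic group to a compatibility condition on its peripheral subgroups. We also show that Nielsen realisation fails for CAT(0) groups in general: a virtually CAT(0) group need not be CAT(0), even if it is torsion free and the index is two.

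The positive results are obtained by closing up an orbit in a product of CAT(0) spaces under filling by minimal discs.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Nielsen realisation problem} is the problem of turning a finite group of symmetries of a fundamental group into a group of isometries. It was solved by Kerckhoff~\cite{Ker} for hyperbolic surfaces, and by Culler, Khramtsov and Zimmermann~\cite{Cul,Khr,Zim} for graphs. Hensel--Kielak~\cite{HK} treated extensions
\[ 1\to A\to \Ab\to H\to 1 \]
in which $H$ is finite and $A$ is a limit group. By gluing along a JSJ decomposition, they built a compact non-positively curved (NPC) space \emph{realising} the extension: its fundamental group is $A$, the group $H$ acts on it by isometries, and lifting this action to the universal cover gives $\Ab$.

For torsion-free $A$, such a space exists exactly when $\Ab$ is a \emph{CAT(0) group}, that is, acts geometrically (properly, cocompactly and by isometries) on a CAT(0) space. The widest form of the problem is therefore whether every finite extension of a CAT(0) group is CAT(0). This is a long-standing question; see Andrew--Hughes--Valiunas~\cite{AHV}, who settle the case of centreless Leary--Minasyan groups. For relatively hyperbolic groups with a suitable supply of walls, CAT(0) spaces can also be produced by the cubulation and truncation methods of Sageev~\cite{Sag} and Hruska--Wise~\cite{HW}.

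\medskip
Our first result needs neither splittings nor walls.

\begin{mainthm}[\ref{flats}]
Let $A$ be a CAT(0) group which is hyperbolic, or hyperbolic relative to virtually abelian subgroups. Then every finite extension $\Ab$ of $A$ is a CAT(0) group. If $A$ is torsion free, the extension is realised by a compact NPC space.
\end{mainthm}

By Hruska--Kleiner~\cite{HrK} these are the CAT(0) groups with isolated flats. They include limit groups~\cite{AB}, fundamental groups of closed negatively curved manifolds, and many groups with property~(T). The assumption that $A$ be CAT(0) is clearly necessary, and according to~\cite{OA2} it does not follow from hyperbolicity.

We deduce the theorem from a \emph{relative Nielsen realisation theorem} (Theorem~\ref{relative}) which allows arbitrary peripheral subgroups. It says that a relatively hyperbolic group $\Ab$ is CAT(0) if and only if $A$ acts geometrically on a CAT(0) space containing equivariant affine copies of CAT(0) spaces for the peripheral subgroups of $\Ab$.

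\smallskip
Our second result answers the general question in the negative.

\begin{mainthm}[\ref{counter}]
For every non-trivial finite group $H$ there is an extension $1\to A\to\Ab\to H\to1$ such that $A$ is the fundamental group of a finite NPC piecewise Euclidean $2$-complex, and $\Ab$ is torsion free and is not a CAT(0) group. Moreover, $A$ is centre-free and $H\to\Out(A)$ is injective.
\end{mainthm}

The closest earlier result is due to Bridson~\cite{Bri}, who showed that the least dimension of a proper semi-simple CAT(0) action can drop on passing to a subgroup of finite index. Our obstruction is a cycle of flat sectors of total angle less than $2\pi$. Such cycles were used by Crisp~\cite{Cri} for actions in dimension two, and in~\cite{OA1}, with no bound on the dimension, to produce an Artin group which is not CAT(0). The new observation is that averaging metrics which avoid this obstruction can create it.

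\smallskip
The proof of the positive results starts from the induced action of $\Ab$ on a product of copies of a CAT(0) space for $A$. The convex hull of an orbit is usually too large to be cocompact. However, by work of Lytchak--Wenger~\cite{LW}, a subset is already CAT(0) in its length metric if it is closed under filling loops by minimal discs. We show that this smaller hull is cocompact in two cases: when all factors but one are scaled down, and when the factors are almost isometric on a large scale. Repeated use of the first case leads to the second. The hull may be viewed as a substitute for Guirardel's core of a product of trees~\cite{Gui}, and its smooth counterpart is the $2$-convex hull studied by Harvey--Lawson~\cite{HL}. Our way of playing convexity off against exponential divergence goes back to Anderson~\cite{And}.

For hyperbolic limit groups, the space in~\cite{HK} is moreover locally CAT($-1$) and of dimension at most $2$. Our method does not recover these two refinements, and we do not know whether finite extensions of CAT($-1$) groups are CAT($-1$).

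\smallskip
We refer to Bridson--Haefliger~\cite{BH} for background on CAT(0) spaces. Section~\ref{sec:counter} can be read independently of the others.

\section{Minimal discs and hulls}\label{sec:hulls}

In this section $Z=Z_1\times\dots\times Z_n$ is a product of proper CAT(0) spaces, with cocompact isometry group, and $\DD$ is the open unit disc.

For a locally Lipschitz map $u\colon\DD\to Z$, let $|\partial_vu|$ be the metric derivative in the direction $v\in S^1$, which exists almost everywhere. We write $\langle F\rangle=\frac1\pi\int_{S^1}F(v)\,dv$. The energy density of $u$ is $e_u=\langle|\partial_vu|^2\rangle$; for a real function $f$ this is $|\nabla f|^2$.

\begin{dfn}
A \emph{minimal disc} is a continuous map $u\colon\overline\DD\to Z$ which on $\DD$ is locally Lipschitz, harmonic (energy minimising in the sense of Korevaar--Schoen~\cite{KS}) and conformal. The last condition means that almost everywhere $|\partial_vu|=\lambda$ is independent of $v$, so that $e_u=2\lambda^2$.

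A \emph{majorisation} of a rectifiable Jordan curve $J$ is a $1$-Lipschitz map from a CAT(0) disc which takes the boundary onto $J$ preserving arc length.
\end{dfn}

We will use the following facts.

\begin{thm}\label{discs}\leavevmode
\begin{enumerate}
\item Every rectifiable Jordan curve in $Z$ is the image of $S^1$ under a minimal disc $u$, and has a majorisation with image in $u(\overline\DD)$ \textup{(\cite[Section 4.2]{LS}, \cite[Theorem 1.2]{LW})}.
\item A complete geodesic space in which every rectifiable Jordan curve has a majorisation is CAT(0) \textup{(\cite[Lemma 3.3]{LW})}.
\item If $f$ is continuous and convex and $u$ is harmonic, then $f\circ u$ is subharmonic \textup{(\cite[Theorem 2]{Fug})}.
\end{enumerate}
\end{thm}

\begin{convention}
Given a minimal disc $u$ and a function $f$ on $Z$, we write $\Delta f$, $\nabla f$ and $\partial_v f$ for the derivatives of $f\circ u$, and we put $\ell_i=|\partial_vu_i|$. All our functions will be smooth functions of finitely many locally Lipschitz convex ones. Their Laplacians are thus Radon measures and obey the usual chain rule.
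\end{convention}

The next lemma is a variant of a computation in~\cite[Section 2.4]{KS}.

\begin{lem}\label{laplace}
Let $\pi$ be the projection onto a closed convex subset of $Z$, and let $f$ be the squared distance to this subset. For a minimal disc $u$, put $\ell_i'=|\partial_v(\pi u)_i|$. Then
\[ \Delta f\geq 2\Big\langle\sum_i(\ell_i-\ell_i')^2\Big\rangle. \]
\end{lem}
\begin{proof}
Take $a,b\in Z$ with projections $a',b'$, and put $\alpha=|ab'|^2-f(a)$ and $\beta=|a'b|^2-f(b)$. Both are at least $|a'b'|^2$, since the angles at the projections are at least $\pi/2$. Reshetnyak's quadrilateral inequality $|ab'|^2+|a'b|^2\leq|aa'|^2+|bb'|^2+2|ab||a'b'|$, applied in each factor, gives
\begin{equation}\label{quad}
2|a'b'|^2\leq\alpha+\beta\leq2\sum_i|a_ib_i||a_i'b_i'|.
\end{equation}
Let $a_s$ and $b_t$ be the points at fractions $s$ and $t$ of $[a,a']$ and $[b,b']$. Applying the CAT(0) inequality along both segments we get
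\begin{align*}
|a_sb_t|^2\leq{}&(1-s)(1-t)|ab|^2+st|a'b'|^2+(1-s)t\alpha+s(1-t)\beta\\
&-(t-s)\big((1-t)f(b)-(1-s)f(a)\big).
\end{align*}
Now let $\varphi\geq0$ be smooth with compact support in $\DD$, and let $u^\varepsilon$ be obtained by moving $u$ a fraction $\varepsilon\varphi$ of the way to $\pi u$. Taking difference quotients above yields, locally uniformly,
\[ |\partial_vu^\varepsilon|^2\leq|\partial_vu|^2-2\varepsilon\varphi\sum_i(\ell_i^2-\ell_i\ell_i')-\varepsilon\,\partial_v\varphi\,\partial_vf+O(\varepsilon^2). \]
As $u$ minimises energy, $\Delta f\geq2\langle\sum(\ell_i^2-\ell_i\ell_i')\rangle$. Finally, \eqref{quad} gives $\sum\ell_i\ell_i'\geq\sum\ell_i'^2$, and the claim follows.
\end{proof}

We now construct the hulls. Let a group $\Gamma$ act properly by isometries on $Z$, and cocompactly on a non-empty closed subset $\mathcal O$. Put $\rho=d(\cdot,\mathcal O)$ and $N_r=\{\rho\leq r\}$. Suppose that every point of $Z$ is assigned, equivariantly, a non-empty set of points of $\mathcal O$, called its \emph{feet}.

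An \emph{inward path} from $x$ is a map $\gamma\colon[0,\frac12]\to Z$ which runs at unit speed along the geodesic from $x$ to a foot of $x$, stopping if it arrives. Let $S_x$ be the union of the closed balls with centre $\gamma(t)$ and radius $t/(1+\rho(x))$, over all such $\gamma$ and $t$. It lies within distance $1$ of $x$. The only purpose of these sets is to make the hull locally compact in its length metric.

\begin{dfn}\label{spanned}
For an open set $V\subseteq Z$ put $\partial_1V=\{z\notin V: d(z,V)\leq1\}$. A \emph{test function} for $V$ is a continuous function $\Psi$ on $V\cup\partial_1V$ such that
\begin{enumerate}
\item $\Psi\circ u$ is subharmonic on $\DD\cap u^{-1}(V)$ for every minimal disc $u$; and
\item $\Psi(z)\leq\Psi(x)$ whenever $z\in S_x\cap V$.
\end{enumerate}
A set $K\subseteq Z$ is \emph{$r$-spanned} if $\rho$ is bounded on $K$, and
\[ \sup_{K\cap V}\Psi\leq\sup_{K\cap\partial_1V}\Psi \]
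for every open set $V$ disjoint from $N_r$ (bounded or not) and every test function $\Psi$ for $V$. Here $\sup\emptyset=-\infty$. We say that $Z$ has \emph{bounded hulls} if for each $r$ the function $\rho$ is bounded on the union of all $r$-spanned sets.
\end{dfn}

\begin{prop}\label{hull}
If $Z$ has bounded hulls, then for each $r$ there is a $\Gamma$-invariant set $\Omega\supseteq N_r$ which, in its length metric, is a proper CAT(0) space with a geometric action of $\Gamma$.
\end{prop}
\begin{proof}
Enlarge $r$ so that $N_r$ is rectifiably connected, and let $K$ be the union of all $r$-spanned sets. It is invariant and contains $N_r$. Both $K$ and its closure are $r$-spanned, so $K$ is closed. If we add to $K$ a minimal disc with boundary in $K$, the result is $r$-spanned by (1) and the maximum principle. If we add $S_x$ with $x\in K$, the result is $r$-spanned by (2). Hence $K$ already contains these sets.

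Let $\Omega$ be the rectifiable path component of $K$ containing $N_r$, with its length metric. It is complete and geodesic, since $K$ is closed in a proper space. A rectifiable Jordan curve in $\Omega$ has a majorisation with image in $K$, by Theorem~\ref{discs}(1). Since its domain is geodesic, this map has image in $\Omega$ and is $1$-Lipschitz for the length metric. So $\Omega$ is CAT(0).

Let $\gamma,\gamma'$ be inward paths from $x,x'\in\Omega$. If $\gamma(t)$ and $\gamma'(t)$ are within $t/(1+\sup_K\rho)$ of each other in $Z$, then $x$ and $x'$ are within $3t$ in $\Omega$. It follows that every subset of $\Omega$ which is bounded in $Z$ is totally bounded in $\Omega$. Thus $\Omega$ is proper. The action is proper because it is so on $Z$, and cocompact because $\rho$ is bounded on $\Omega$.
\end{proof}

To bound spanned sets we will climb inside them in short steps.

\begin{lem}\label{step}
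There is a constant $C>0$, depending only on $Z$, with the following property. Let $K$ be $r$-spanned, let $z\in K$ satisfy $\rho(z)\geq r+1$, and let $B$ be the open unit ball about $z$. Let $\Psi$ be continuous on $B\cup\partial_1B$, and suppose that for some $c>0$ we have $\Delta\Psi\geq c\,e_u$ over $B$ for every minimal disc $u$, and $\Psi(x')\leq\Psi(x)-c\,d(x,x')$ whenever $x'\in S_x\cap B$. Then there is $z'\in K$ with $d(z,z')\leq2$ and $\Psi(z')\geq\Psi(z)+c/C$.
\end{lem}
\begin{proof}
By cocompactness, $\partial_1B$ has a $\frac12$-dense subset $Q$ with at most $N$ points, where $N$ depends only on $Z$. Choose $\mu$ so that $\kappa=e^{-\mu/4}-Ne^{-\mu}>0$, and put
\[ \beta=-\sum_{q\in Q}e^{-\mu\, d(\cdot,q)^2}. \]
Then $\beta\leq\beta(z)-\kappa$ on $\partial_1B$. For some $C_0$ depending only on $N$ and $\mu$, the function $\beta$ is $C_0$-Lipschitz, and the chain rule gives $\Delta\beta\geq-C_0e_u$, as $\beta$ is an increasing function of convex functions. So $\Psi+c\beta/C_0$ is a test function for $B$, and $C=2C_0/\kappa$ works.
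\end{proof}

\section{Models}

In this section and the next two we fix an extension $1\to A\to\Ab\to H\to1$ with $n=|H|$ finite, where $\Ab$ is finitely generated and hyperbolic relative to subgroups $P_1,\dots,P_m$ (possibly $m=0$). Suppose that each $P_k$ acts geometrically on a CAT(0) space $Y_k$, and form the $\Ab$-space
\[ Y=\Ab\ \sqcup\ \bigsqcup_k\Ab\times_{P_k}Y_k. \]
Its components, which are points or copies of the spaces $Y_k$, will be called \emph{pieces}.

\begin{dfn}
A \emph{model} is a CAT(0) space $X$ with a geometric action of $A$, together with an $A$-equivariant map $\iota\colon Y\to X$ which on each piece is a bi-Lipschitz embedding and is \emph{affine}, that is, takes constant speed geodesics to constant speed geodesics.
\end{dfn}

Let $g_1=1,g_2,\dots,g_n$ be coset representatives of $A$. Given a model $X$, let $X_i$ be the same space with the action $a\cdot x=g_iag_i^{-1}x$ and the map $\iota_i(y)=\iota(g_iy)$. It is again a model. We write $d_i$ for its metric and for the induced pseudo-metric on $Y$. The action of $\Ab$ on $Y$ permutes these pseudo-metrics.

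\begin{dfn}
The \emph{distortion} $\Lambda(X)$ is the infimum of the numbers $\Lambda\geq1$ such that, for all $i$ and $j$, the function $d_i-\Lambda d_j$ is bounded above on $Y\times Y$ and is non-positive on each piece.
\end{dfn}

The distortion is finite, by the \v Svarc--Milnor lemma and because there are finitely many $A$-orbits of pieces.

For $0<\delta\leq1$ we consider the product
\[ Z_\delta(X)=X_1\times\delta X_2\times\dots\times\delta X_n, \]
where $\delta X_i$ denotes $X_i$ rescaled by $\delta$. We write $d_Z$ for its metric. It receives the map $\hat\iota=(\iota_1,\dots,\iota_n)$, and we put $\mathcal O=\hat\iota(Y)$. If $\delta<1$ we take $\Gamma=A$. The space $Z_1(X)$ is the space of $A$-equivariant maps $\Ab\to X$, so $\Ab$ acts on it properly, permuting the factors, and $\hat\iota$ is $\Ab$-equivariant. For $\delta=1$ we therefore take $\Gamma=\Ab$.

Fix $D$ such that $\iota(Y)$ is $D$-dense in $X$. If $\delta<1$, the feet of $z$ are the points $\hat\iota(y)$ with $d_1(z_1,\iota_1y)\leq D$. If $\delta=1$, they are the points $\hat\iota(y)$ with $d_i(z_i,\iota_iy)\leq D$ for some $i$. We are now in the setting of Section~\ref{sec:hulls}.

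\smallskip
Every model is hyperbolic relative to the images of the pieces. This enters only through the following standard facts.

\begin{lem}\label{transient}
Let $X$ be a proper geodesic space, hyperbolic relative to a family of closed subsets. For $D$ large enough, every geodesic $[x,x']$ has a subset of \emph{transient} points, containing $x$ and $x'$, such that:
\begin{enumerate}
\item every path from $x$ to $x'$ of length at most $\ell$, where $\ell\geq2$, passes within $D\log\ell$ of each transient point;
\item a subsegment without transient points lies within $D$ of a single peripheral set;
\item if $\pi$ is a closest point projection to a peripheral set $F$ and $d(\pi x,\pi x')\geq D$, then $\pi x$ and $\pi x'$ lie within $D$ of transient points.
\end{enumerate}
\end{lem}
\begin{proof}
For (1) and (2) see Lemma 4.4 and the proof of Proposition 4.6 in~\cite{Sis1}. In (3), the geodesic contains points $w$ and $w'$ uniformly close to $\pi x$ and $\pi x'$, by~\cite[Lemma 1.15]{Sis2}. The segment $[w,w']$ stays uniformly close to $F$ by quasiconvexity. Going from $w$ towards $x$, the distance to $F$ grows at unit rate up to a bounded error, as $\pi x$ is a closest point. Suppose that a long segment centred at $w$ had no transient points. By (2) it would stay close to a peripheral set. Distinct peripheral sets have bounded coarse intersection, so one half of the segment forces this set to be $F$, and the other half gives a contradiction. The same applies to $w'$.
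\end{proof}

\begin{convention}
We will argue by contradiction, using a sequence of models of bounded distortion, a fixed $\delta$, a sequence of $r$-spanned sets $K\subseteq Z_\delta(X)$, and scales $R\to\infty$. The index is suppressed, statements are meant for large index, and we pass to subsequences freely. The letter $c$ denotes positive constants which, like those implicit in $O(\cdot)$, do not depend on the index. An estimate proved for every sequence of points of a given kind holds uniformly for such points.

We will always be free to take $R$ so large that $r$ and the constants attached to the model are at most $\log R$. These include $D$, the constant of Lemma~\ref{step}, and the additive constants comparing the $d_i$. By choosing a nearby point of $Y$, we may then regard a point of $X_i$ as a point of any $X_j$, with errors $O(\log R)$. Pieces are identified with their images, and we write $d=d_1$.
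\end{convention}

For $z\in Z_\delta(X)$ with a foot $p$, the numbers $\rho(z)$, $d_Z(z,p)$ and $\max_{i,j}d(z_i,z_j)$ agree up to bounded factors and additive errors $O(\log R)$.

\begin{dfn}
Let $d(x,x')=O(R)$. We say that $y$ \emph{separates} $x$ from $x'$ if every path from $x$ to $x'$ of length at most polynomial in $R$ passes within $o(R)$ of $y$.
\end{dfn}

This notion does not depend on the space $X_i$ in which the paths are taken. The following properties are immediate from the definition and Lemma~\ref{transient}.
\begin{enumerate}
\item[(S1)] If $y$ separates $x$ from $x'$, then in each $X_i$ the geodesic $[x,x']$ passes within $o(R)$ of $y$.
\item[(S2)] Separation persists if $x$ and $x'$ are moved along paths of polynomial length which stay at distance at least $cR$ from $y$.
\item[(S3)] Transient points of $[x,x']$ separate $x$ from $x'$. So do $\pi x$ and $\pi x'$, if $\pi$ is the projection to a piece in $X_1$ and $d(\pi x,\pi x')\geq cR$.
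\end{enumerate}

Say that a function $\Psi$ \emph{descends at $z$ with slope $a$} if $\Psi(\gamma(t))\leq\Psi(z)-at$ for every inward path $\gamma$ from $z$. If moreover $\rho(z)\geq cR$, and $\Psi$ is $O(a)$-Lipschitz on the unit ball about $z$, then the definition of $S_z$ gives
\begin{equation}\label{descent}
\Psi(z')\leq\Psi(z)-\tfrac a4\,d_Z(z,z')\qquad\text{for all }z'\in S_z.
\end{equation}

Given a set $V$ and a point $x\in K\cap V$, call $z$ \emph{reachable} if it lies within distance $2$ of $K$, and is joined to $x$ by a path of length at most $R^3$ which stays within distance $2$ of $V$.

\begin{lem}\label{escape}
Suppose that at every reachable point $z$ we have $\rho(z)\geq cR$ and $\Psi(z)=O(R^2)$, and $\Psi$ descends with slope $cR$. Suppose also that on the unit ball about each such $z$ the function $\Psi$ is $O(R)$-Lipschitz and satisfies $\Delta\Psi\geq c\,e_u$. Then there is a reachable point $x'\in K\smallsetminus V$ with $\Psi(x')\geq\Psi(x)$.
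\end{lem}
\begin{proof}
Start at $x$ and apply Lemma~\ref{step} repeatedly. By \eqref{descent} we may continue as long as we are in $V$ and have made fewer than $R^3/4$ steps. Each step increases $\Psi$ by at least $c/\log R$, so we leave $V$ within $O(R^2\log R)$ steps.
\end{proof}

\section{Bounding the hulls}

We may assume in this section that $n\geq2$.

\begin{prop}[Small weights]\label{small}
For every $L>1$ there is $\delta\in(0,1)$ such that $Z_\delta(X)$ has bounded hulls for every model with $\Lambda(X)<L$.
\end{prop}
\begin{proof}
Put $\theta=1/(100L^4)$ and $\alpha=\theta/(2L)$. Choose first $\eta>0$ and then $\delta>0$ so that
\begin{gather*}
8nL\eta\leq\alpha^2,\qquad \eta(5+|\log\theta|)\leq\alpha^2,\\
\delta<\theta,\qquad 3nL\delta<1,\qquad L^2+4\eta+\eta\log(3nL\delta)<0.
\end{gather*}
Let $\sigma(z)=\max_jd(z_1,z_j)$. If the statement fails for $X$, then for some $r$ there are $r$-spanned sets $K$ with $R=\sup_K\sigma\to\infty$.

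\smallskip
\emph{Step 1. Along no subsequence are there $x\in K$, an index $j$, and a point $y\in Y$ which separates $x_1$ from $x_j$ and has $d$-distance at least $\theta R$ from both.}

Suppose otherwise, and consider the convex functions
\[ t_1(z)=d_1(z_1,y),\qquad t(z)=d_j(z_j,y),\qquad s(z)=d_Z(z,\hat\iota y). \]
We will apply Lemma~\ref{escape} to
\[ V=\{t_1>\delta R,\ t>\alpha R\},\qquad \Psi=t^2+\eta\big(s^2+R^2\log(s/R)\big). \]
Lemma~\ref{laplace} gives $\Delta s^2\geq2e_u=4\lambda^2$, and conformality gives $|\nabla s|\leq\lambda$. Hence $\log s$ is subharmonic where $s>0$, and there $\Delta\Psi\geq2\eta e_u$.

Let $z$ be reachable. Then $\sigma(z)\leq R+o(R)$, and by (S2) the point $y$ separates $z_1$ from $z_j$. By (S1) we obtain $\rho(z)\geq cR$ and
\[ t_1\leq R+o(R),\qquad t\leq LR+o(R),\qquad t_1\leq s\leq t_1+2nL\delta R\leq2R. \]
So $\Psi(z)=O(R^2)$, and $\Psi$ is $O(R)$-Lipschitz near $z$. A foot $p$ of $z$ satisfies $d_Z(z,p)\leq nL\delta R$. By (S1), the convex function $t^2$ falls to $o(R^2)$ somewhere on $[z,p]$, so it descends at $z$ with slope $(\alpha^2-o(1))R/(nL\delta)$. The remaining term of $\Psi$ is $(7\eta R/\delta)$-Lipschitz on the unit ball about $z$. Thus $\Psi$ descends with slope $cR$.

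We obtain a reachable $x'\in K\smallsetminus V$ with
\[ \Psi(x')\geq\Psi(x)\geq(4\alpha^2+\eta\log\theta-o(1))R^2\geq(3\alpha^2-o(1))R^2. \]
But if $t(x')\leq\alpha R$, then $\Psi(x')\leq(\alpha^2+5\eta)R^2\leq2\alpha^2R^2$. If instead $t_1(x')\leq\delta R$, then $s(x')\leq3nL\delta R$, and so $\Psi(x')<0$. This proves Step 1.

\smallskip
\emph{Step 2.} Take $x\in K$ and $j$ with $d(x_1,x_j)\geq R-1$. By Step 1 and (S3), all transient points of $[x_1,x_j]$ lie within $\theta R+o(R)$ of its ends. Hence $x_1$ and $x_j$ are within $d$-distance $\theta R+o(R)$ of a piece $F$. Let $h(z)$ be the distance in the unscaled product $X_1\times X_j$ from $(z_1,z_j)$ to the closed convex set $(\iota_1,\iota_j)(F)$. This is a convex $\delta^{-1}$-Lipschitz function on $Z_\delta(X)$, and $h(x)\geq R/(2L)-o(R)$. Put $\tau(z)=\max\{d_1(z_1,F),d_j(z_j,F)\}$ and
\[ V=\{\tau<2L\theta R,\ \ h>R/(3L),\ \ \rho<1+\textstyle\sup_K\rho\}, \]
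so that $x\in V$.

If $z$ is within distance $1$ of $V$ and $p$ is a foot of $z$, then
\[ h(p)\leq(1+L)\tau(z)+o(R)\leq R/(20L). \]
Thus $h(z)-h(p)\geq cR$, which implies $\rho(z)\geq cR$. Since $d_Z(z,p)=O(R)$, the function $h$ descends at $z$ with slope $c$. So $V$ misses $N_r$, and by \eqref{descent} $h$ is a test function for $V$. Hence there is $x'\in K\cap\partial_1V$ with $h(x')>R/(3L)$. Necessarily $\tau(x')=2L\theta R+O(1)$.

Let $\pi$ be the projection to $F$ in $X_1$, and let $b=d(\pi x_1',\pi x_j')$. Using the point $\pi x_1'$ of $F$ to estimate $h$, we get
\[ R/(3L)<h(x')\leq(1+L^2)\tau(x')+Lb+o(R), \]
whence $b\geq2\theta R$. By (S3), both projections separate $x_1'$ from $x_j'$. One of $x_1',x_j'$ has $d$-distance at least $2\theta R-o(R)$ from $F$, and its projection is at distance at least $b$ from the other. This contradicts Step 1.
\end{proof}

\begin{prop}[Equal weights]\label{equal}
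There is $\varepsilon>0$ such that $Z_1(X)$ has bounded hulls for every model with $\Lambda(X)<1+\varepsilon$.
\end{prop}
\begin{proof}
Put $\sigma(z)^2=\sum_{i<j}d(z_i,z_j)^2$. If the statement fails, there are models with $\Lambda(X)\to1$ and $r$-spanned sets $K$ for which $R=\sup_K\sigma$ grows as fast as we please. We may then assume that $d_i=d+o(R)$ for points at distance $O(R)$.

The plan is to approximate $\sigma^2$, near a point of $K$ where it is almost maximal, by a convex function. After subtracting a small penalty for moving away from that point, we will still be able to move within $K$, and this will lead to a contradiction.

\smallskip
\emph{Step 1. An extremal point.} Call a sequence $x\in K$ \emph{extremal} if $\sigma(x)=R-o(R)$. Call a pair $ij$ \emph{split} if some point $y_{ij}$ separates $x_i$ from $x_j$ and is at distance at least $cR$ from both. Among extremal sequences defined along subsequences, choose $x$ with the largest number of split pairs.

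If $ij$ is not split, then by maximality and (S3) the transient points of $[x_i,x_j]$ lie within $o(R)$ of its ends. After passing to a subsequence, either $d(x_i,x_j)=o(R)$, or the pair is \emph{peripheral}: $d(x_i,x_j)\geq cR$ and both points lie within $o(R)$ of a piece $F_{ij}$. Let $E$ be the set of split and peripheral pairs. Being at distance $o(R)$ is an equivalence relation with at least two classes, so $E$ is the edge set of a connected graph on $\{1,\dots,n\}$ of diameter at most $2$.

\smallskip
\emph{Step 2. The approximation.} For a split pair, put $h_{ij}=t_{ij}+t_{ji}$, where $t_{ij}(z)=d_i(z_i,y_{ij})$ and $t_{ji}(z)=d_j(z_j,y_{ij})$. For a peripheral pair, let $h_{ij}(z)$ be $\sqrt2$ times the distance from $(z_i,z_j)$ to $(\iota_i,\iota_j)(F_{ij})$. Let $\mathcal F$ consist of the functions $t_{ij},t_{ji}$ of the split pairs and the functions $h_{ij}$ of the peripheral pairs. All of them are convex and $\sqrt2$-Lipschitz. Let $\tau(z)$ be the largest of the distances $d_i(z_i,F_{ij})$ and $d_j(z_j,F_{ij})$ over the peripheral pairs, or $0$ if there are none. Put
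\[ V(a)=\{\tau<aR,\ \ |h-h(x)|<aR\text{ for all }h\in\mathcal F\}, \]
and fix $\theta>0$ with $h(x)\geq20\theta R$ for all $h\in\mathcal F$. We claim that
\begin{equation}\label{approx}
h_{ij}(z)=d(z_i,z_j)+o(R)
\end{equation}
holds for peripheral pairs whenever $z\in V(2\theta)$, and for split pairs whenever $z$ is joined to $x$ by a path of polynomial length in $V(2\theta)$.

For split pairs this follows from (S1) and (S2). For a peripheral pair we have
\[ h_{ij}(z)^2=2\min_{q\in F_{ij}}\big(d(z_i,q)^2+d(z_j,q)^2\big)+o(R^2), \]
so it suffices to show that the midpoint of $[z_i,z_j]$ is within $o(R)$ of $F_{ij}$. Let $b$ be the distance between the projections of $z_i$ and $z_j$ to $F_{ij}$. Taking $q$ halfway between them gives $18\theta R\leq h_{ij}(z)\leq b+4\theta R+o(R)$. So $d(z_i,z_j)\geq b\geq13\theta R$, and by (S3) the geodesic $[z_i,z_j]$ comes within $o(R)$ of $F_{ij}$ at distance at most $3\theta R$ from either end. Convexity of $F_{ij}$ now proves the claim.

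We put $V=V(\theta)$ and, for a small constant $\eta\in(0,1)$,
\[ \Phi=\sum_{ij\in E}h_{ij}^2,\qquad \Psi=\Phi-\eta\sum_{h\in\mathcal F}(h-h(x))^2. \]
Then $\Psi(x)=R^2-o(R^2)$. On $V(2\theta)$ we have $\Phi\geq cR^2$ and $\Psi=O(R^2)$, and $\Psi$ is locally $O(R)$-Lipschitz.

\smallskip
\emph{Step 3. Descent.} Let $z$ be reachable or, if no pair is split, any point within distance $2$ of $V$. Let $p$ be a foot of $z$. By \eqref{approx} and the connectedness of $E$, both $\rho(z)$ and $d_Z(z,p)$ lie between $cR$ and $O(R)$. Let $z^s$ be the point at fraction $s$ of $[z,p]$, where $s>0$ is a constant so small that $d_Z(z,z^s)\leq\theta R/2$. Then \eqref{approx} also holds at $z^s$.

Since $d_i=d+o(R)$, the CAT(0) inequality places $z_i^s$ within $o(R)$ of the point at fraction $s$ of the geodesic from $z_i$ to $p$ in $X_1$. Convexity of the metric of $X_1$ gives $d(z_i^s,z_j^s)\leq(1-s)d(z_i,z_j)+o(R)$, and therefore
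\[ \Phi(z^s)\leq(1-s)^2\Phi(z)+o(R^2). \]
As $\Phi$ is convex, it descends at $z$ with slope $cR$. The penalty term is locally $O(\eta R)$-Lipschitz, so for small $\eta$ the function $\Psi$ also descends with slope $cR$.

\smallskip
\emph{Step 4. If some pair is split, then $\Delta\Psi\geq c\,e_u$ over $V(2\theta)$.} For a split pair write $t=t_{ij}$ and $t'=t_{ji}$. Lemma~\ref{laplace} gives $\Delta t^2\geq2\langle\ell_i^2\rangle$, and so
\[ t\Delta t\geq\langle\ell_i^2-|\partial_vt|^2\rangle\geq\langle(\ell_i-|\partial_vt|)^2\rangle. \]
The same holds for $t'$, whence
\begin{align*}
\Delta h_{ij}^2&\geq2\big\langle(\ell_i-|\partial_vt|)^2+(|\partial_vt|-|\partial_vt'|)^2+(|\partial_vt'|-\ell_j)^2\big\rangle\\
&\geq\tfrac13\big\langle(\ell_i-\ell_j)^2+(\ell_i-|\partial_vt|)^2\big\rangle.
\end{align*}
For a peripheral pair, the ratio of $d_i$ and $d_j$ on $F_{ij}$ tends to $1$ uniformly. In the notation of Lemma~\ref{laplace} we thus have $|\ell_i'-\ell_j'|\leq o(1)\lambda$, and
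\[ \Delta h_{ij}^2\geq4\big\langle(\ell_i-\ell_i')^2+(\ell_j-\ell_j')^2\big\rangle\geq\langle(\ell_i-\ell_j)^2\rangle-o(1)e_u. \]
Fix one split pair $kl$, and let $t=t_{kl}$. We have shown that $\Delta\Phi\geq\frac13\langle q\rangle-o(1)e_u$, where
\[ q=(\ell_k-|\partial_vt|)^2+\sum_{ij\in E}(\ell_i-\ell_j)^2. \]
As $E$ has diameter at most $2$, every $\ell_i$ is within $\sqrt{3q}$ of $|\partial_vt|$. Since $\sum\ell_i^2=\lambda^2$, we get $(\lambda-\sqrt n\,|\partial_vt|)^2\leq3nq$. Now $\lambda$ is independent of $v$, whereas $\partial_vt$ is linear in $v$. For every $a$, the mean of $(\lambda-a|\cos\phi|)^2$ over $\phi$ is at least $(1-8/\pi^2)\lambda^2$. Hence $\langle q\rangle\geq c\,e_u$, and so $\Delta\Phi\geq c\,e_u$.

For $h\in\mathcal F$ we have $|h-h(x)|\leq h$ on $V(2\theta)$, so $\Delta(h-h(x))^2\leq2h\Delta h+2e_u$. Also $\sum_{\mathcal F}2h\Delta h\leq\Delta\Phi$. Thus $\Delta\Psi\geq(1-\eta)\Delta\Phi-2n^2\eta\,e_u$, which proves Step 4 for small $\eta$.

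\smallskip
\emph{Step 5. Conclusion.} If some pair is split, we apply Lemma~\ref{escape}. If none is, then $\Psi$ differs by a constant from the convex function $\sum_{\mathcal F}\big((1-\eta)h^2+2\eta h(x)h\big)$. By Step 3 and \eqref{descent} it is then a test function for $V$, and $V$ misses $N_r$. In both cases we find $x'\in K\smallsetminus V$, within distance $2$ of $V$, such that \eqref{approx} holds at $x'$ and $\Psi(x')\geq\Psi(x)-1$. Therefore
\[ R^2-o(R^2)\leq\Psi(x')\leq\sigma(x')^2-\eta\sum_{h\in\mathcal F}(h(x')-h(x))^2+o(R^2). \]
As $\sigma(x')\leq R$, the sequence $x'$ is extremal, and $h(x')-h(x)=o(R)$ for every $h\in\mathcal F$. Since $x'\notin V$, we must have $\tau(x')\geq\theta R$. Along a subsequence, this is witnessed by a fixed peripheral pair. By (S3) and the bound on $b$ in Step 2, that pair is split for $x'$. By (S2), the pairs split for $x$ are still split for $x'$. This contradicts the choice of $x$.
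\end{proof}

\section{Relative Nielsen realisation}

\begin{thm}[Relative Nielsen realisation]\label{relative}
Let $1\to A\to\Ab\to H\to1$ be an extension with $H$ finite, where $\Ab$ is finitely generated and hyperbolic relative to $P_1,\dots,P_m$. The following are equivalent.
\begin{enumerate}
\item $\Ab$ is a CAT(0) group.
\item Each $P_k$ acts geometrically on a CAT(0) space $Y_k$, the group $A$ acts geometrically on a CAT(0) space $X$, and there is an $A$-equivariant map
\[ \bigsqcup_k\Ab\times_{P_k}Y_k\to X \]
which is an affine bi-Lipschitz embedding on each component.
\end{enumerate}
Given \textup{(2)}, the CAT(0) space for $\Ab$ can be chosen to receive an $\Ab$-equivariant map of the same kind.
\end{thm}
\begin{proof}
Assume (2), so that a model exists. Let $\Lambda_0$ be the infimum of the distortions of all models. We claim that $\Lambda_0=1$. Granting this, Propositions~\ref{equal} and~\ref{hull} give a CAT(0) space $\Omega\subseteq Z_1(X)$, for a suitable model $X$, on which $\Ab$ acts geometrically. The image of each piece under $\hat\iota$ is convex in the product and lies in $\Omega$, so $\hat\iota$ is the required map.

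To prove the claim, fix $L>\Lambda_0$, let $\delta$ be given by Proposition~\ref{small}, and put $W=1+(n-1)\delta^2$. Take any $\Lambda\in(\Lambda_0,L)$ and a model $X$ with $\Lambda(X)<\Lambda$. For each $r$, Proposition~\ref{hull} gives a space $\Omega$ with $N_r\subseteq\Omega\subseteq Z_\delta(X)$, and $(\Omega,\hat\iota)$ is a model. Put
\[ M^2=W\Lambda^2-\delta^2(\Lambda^2-1). \]
For every $j$, the function $d_Z-Md_j$ is bounded above on $Y\times Y$, and is non-positive on each piece.

Fix $\varepsilon>0$. Cut a geodesic of $X_j$ into segments of a large fixed length (and one shorter segment), replace the division points by nearby points of $Y$, and join their images by geodesics of $Z_\delta(X)$. If $r$ is large enough, the resulting path lies in $N_r$. This shows that, for large $r$ and some constant $C$, the length metric of $\Omega$ satisfies
\[ \sqrt W\,\min_jd_j\leq d_\Omega\leq(M+\varepsilon)\min_jd_j+C \]
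on $Y\times Y$. On each piece $d_\Omega=d_Z$, so there the same holds with $C=0$. Since $\min_jd_j$ is $\Ab$-invariant, we conclude that $\Lambda(\Omega)\leq(M+\varepsilon)/\sqrt W$. Letting $\varepsilon\to0$ and $\Lambda\to\Lambda_0$ gives
\[ \Lambda_0^2\leq\Lambda_0^2-\frac{\delta^2}W(\Lambda_0^2-1), \]
and so $\Lambda_0=1$.

\smallskip
Conversely, let $\Ab$ act geometrically on a CAT(0) space $X$, and let $F$ be an orbit of $P_k$. It suffices to show that $\rho=d(\cdot,F)$ is bounded on the closed convex hull of $F$, since this hull can then serve as $Y_k$.

We use Definition~\ref{spanned} with $Z=X$, $\mathcal O=F$ and $r=0$, but we now take as test functions the continuous functions which are convex along the geodesics contained in $V$. The set $F$ is spanned, and a spanned set remains so when we add a geodesic between two of its points. As in Proposition~\ref{hull}, it is therefore enough to bound $R=\sup_K\rho$ uniformly over spanned sets $K$.

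Take $x\in K$ with $\rho(x)\geq R-1$, and a closest point $y\in F$. The function $\beta$ in the proof of Lemma~\ref{step} has second derivative uniformly bounded below along unit speed geodesics, and $d(\cdot,y)^2$ has second derivative at least $2$. That proof thus shows that from any $z\in K$ with $\rho(z)\geq1$ we can move to a point of $K$ within distance $2$, increasing $d(\cdot,y)^2$ by a definite amount. Starting at $x$, after $O(R^2)$ steps we reach $z\in K$ with $\rho(z)<1$ or $d(z,y)\geq2R$. Continue along the geodesic from $z$ to a closest point $y'\in F$. We have built a path from $x$ to $y'$ of length $O(R^2)$ which stays at distance at least $R-3$ from $y$. By parts (1) and (3) of Lemma~\ref{transient}, this bounds $R$.
\end{proof}

\section{Nielsen realisation for groups with isolated flats}

When the peripheral subgroups are virtually abelian, the compatibility required in Theorem~\ref{relative} is automatic.

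\begin{thm}\label{flats}
Let $A$ be a CAT(0) group which is hyperbolic, or hyperbolic relative to virtually abelian subgroups. Then every finite extension $\Ab$ of $A$ is a CAT(0) group. If $A$ is torsion free, the extension is realised by a compact NPC space.
\end{thm}
\begin{proof}
We may discard the virtually cyclic peripheral subgroups of $A$, by~\cite[Corollary 1.14]{DS}. The remaining ones are not properly relatively hyperbolic. By~\cite[Theorem 4.8]{BDM}, any group quasi-isometric to $A$ is then hyperbolic relative to subgroups quasi-isometric to them. So $\Ab$ is hyperbolic relative to finitely generated virtually abelian subgroups $P_1,\dots,P_m$, with $m\geq0$. Each $P_k$ acts geometrically on a Euclidean space $Y_k$.

Let $A$ act geometrically on a CAT(0) space $X$. Let $F$ be a piece of $Y$, and let $Q$ be its stabiliser in $A$. By the flat torus theorem~\cite[II.7.2]{BH}, $Q$ acts geometrically on a flat $F'\subseteq X$. Choose a normal subgroup $T$ of finite index in $Q$ which acts as a lattice of translations on both $F$ and $F'$. The $T$-equivariant affine maps $F\to F'$ are bijective, and they form a non-empty affine space. The finite group $Q/T$ acts affinely on this space, and a fixed point is a $Q$-equivariant affine isomorphism $F\to F'$.

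Doing this for one piece in each $A$-orbit verifies condition (2) of Theorem~\ref{relative}. Hence $\Ab$ acts geometrically on a CAT(0) space $\Omega$. If $A$ is torsion free then it acts freely, and $\Omega/A$ realises the extension.
\end{proof}

\section{Failure of Nielsen realisation for CAT(0) groups}\label{sec:counter}

The example rests on the following picture. Join the vertices of a regular hexagon to a point slightly off its centre; the six angles at this point add up to $2\pi$. Now do the same for the opposite point, and average the squared edge lengths of the two configurations. The result is a pyramid over the hexagon, whose angles at the apex add up to less than $2\pi$. We force this average by making elements conjugate, a way of constraining translation lengths which goes back to Gersten~\cite{Ger}.

\begin{thm}\label{counter}
For every non-trivial finite group $H$ there is an extension $1\to A\to\Ab\to H\to1$ such that $A$ is the fundamental group of a finite NPC piecewise Euclidean $2$-complex, and $\Ab$ is torsion free and is not a CAT(0) group. Moreover, $A$ is centre-free and $H\to\Out(A)$ is injective.
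\end{thm}
\begin{proof}
\emph{Step 1. The groups.} Write $H=\{h_1=1,h_2,\dots,h_n\}$, and choose positive integers $k,l$ with
\[ n<k^2/l^2\leq9n/8. \]
(For $n=2$ take $k=3$ and $l=2$.) Below, $i\in\Z/6$ and $2\leq j\leq n$. Let $B$ be the free product of the right-angled Artin group $\langle a_i\mid[a_i,a_{i+1}]\rangle$ with the groups $\langle e_{ij},f_{ij}\rangle\cong\Z^2$. Put
\[ b_i=a_i^{-1}a_{i+1},\qquad c_{i1}=a_i,\qquad c_{ij}=e_{ij}f_{ij}. \]
Let $\Ab$ be the multiple HNN extension of $B$ which has a stable letter $t$, with relation $t^{-1}gt=g'$, for each of the following pairs $(g,g')$:
\[ (b_i,b_0)\ \ (i\neq0),\quad (e_{ij},c_{i,j-1}),\quad (e_{ij}f_{ij},e_{ij}f_{ij}^{-1}),\quad (c_{in}^{\,l},b_0^k),\quad (f_{ij},a_i). \]
Define $\Ab\to H$ by sending the stable letter of $(f_{ij},a_i)$ to $h_j$, and all other generators to $1$. Let $A$ be the kernel.

The group $\Ab$ is torsion free because $B$ is. The edge groups are cyclic, so $B$ fixes exactly one vertex of the Bass--Serre tree. The centraliser of $B$ in $\Ab$ is therefore the centre of $B$, which is trivial. As $B\leq A$, this proves the last assertion of the theorem.

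\smallskip
\emph{Step 2. An NPC complex for $A$.} Let $S$ be the presentation complex of $B$, which is a union of tori. The group $A$ is the fundamental group of a complex $K$ made of copies $S_h$ of $S$, for $h\in H$, and of one cylinder for each $h$ and each pair above. The cylinder of $(f_{ij},a_i)$ joins $f_{ij}$ in $S_h$ to $a_i$ in $S_{hh_j}$. The other cylinders have both ends in $S_h$.

Let $v_i$ be the vertices of a regular hexagon of side $1$ centred at the origin of the plane. Choose vectors $p_h$ with
\[ \sum_{h\in H}p_h=0,\qquad |p_h|^2=\frac{k^2}{nl^2}-1\leq\frac18. \]
In $S_h$, give the torus of $\langle a_i,a_{i+1}\rangle$ the flat metric in which the generators are the translations by $v_i-p_h$ and $v_{i+1}-p_h$. Let $\theta_i$ be the angle between these vectors. Then $\sum\theta_i=2\pi$. Since $1/\sqrt8<(\sqrt3-1)/2$, the point $p_h$ lies outside the disc with diameter $[v_i,v_{i+1}]$, and so each $\theta_i$ is acute. Give the torus of $\langle e_{ij},f_{ij}\rangle$ the rectangular metric defined inductively by $|e_{ij}|=|c_{i,j-1}|$ and $|f_{ij}|=|v_i-p_{hh_j}|$.

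We check the link condition in $S_h$. Each rectangular torus contributes an isolated circle of length $2\pi$. The rest of the link has vertices $a_i^\pm$, with an edge from $a_i^\pm$ to $a_{i+1}^\pm$ of length $\theta_i$ if the signs agree and $\pi-\theta_i$ otherwise. Project an embedded cycle to the hexagon $\Z/6$. If it covers the hexagon, then its length is at least $\sum\theta_i=2\pi$. If its image is one edge, then it is the link of a torus. Otherwise its image is an arc with at least two edges. Over each end of the arc the cycle contains a path $a_{i'}^+,a_i^\pm,a_{i'}^-$ of length $\pi$, and these two paths share no edge. So $S_h$ is NPC, and its tori are locally convex.

In $S_h$ we have $|b_i|=1$ and
\[ |c_{in}|^2=\sum_{h'\in H}|v_i-p_{h'}|^2=k^2/l^2. \]
Hence the two ends of each cylinder are represented by closed geodesics of the same length, which we take through the vertices of the complexes $S_h$. Gluing in flat cylinders makes $K$ an NPC complex~\cite[II.11.13]{BH}.

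\smallskip
\emph{Step 3. A short loop at infinity.} Suppose that $\Ab$ acts geometrically on a CAT(0) space $X$, and let $\|g\|$ denote translation length. By the flat torus theorem~\cite[II.7.1]{BH}, each torus group acts as a lattice of translations on a flat plane in $X$. Conjugate elements have equal translation lengths. So $e_{ij}$ and $f_{ij}$ are orthogonal, and by induction $\|c_{ij}\|^2=j\|a_i\|^2$. It follows that
\[ \|a_i\|^2=\frac{k^2}{nl^2}\|b_0\|^2>\|b_0\|^2=\|b_i\|^2 \]
for every $i$. The translations $a_i$ and $a_{i+1}$ thus span an isosceles triangle whose base is shorter than its legs, and the angle between them is less than $\pi/3$.

Let $\xi_i\in\partial X$ be the forward endpoint of the axes of $a_i$. The arcs from $\xi_i$ to $\xi_{i+1}$ in the boundaries of the six flats form a loop $\xi$ of length less than $2\pi$ in the angular metric. This metric is CAT(1)~\cite[II.9.13]{BH}, and $\xi$ stays at distance less than $\pi$ from $\xi_0$. So $\xi$ can be contracted to $\xi_0$ along geodesics, and the contraction is also continuous in the cone topology. Fix $x_0\in X$, and let $\gamma_N$ be the loop traced at distance $N$ by the rays from $x_0$ to $\xi$. We conclude that $\gamma_N$ is null-homotopic within the sphere of radius $N$ about $x_0$.

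\smallskip
\emph{Step 4. The contradiction.} Let $o$ be the base vertex of the universal cover $\widetilde K$, lying over $S_1$. The correspondence $ax_0\mapsto ao$, for $a\in A$, is at bounded distance from a continuous quasi-isometry $\phi\colon X\to\widetilde K$; one obtains it from a partition of unity by taking barycentres in $\widetilde K$.

Let $E_i\subseteq\widetilde K$ be the plane through $o$ covering the torus of $\langle a_i,a_{i+1}\rangle$, with $o$ as its origin. Translation length in $X$ defines a Euclidean norm on $E_i$. Let $\zeta_N$ be the loop formed by the points of norm $N$ in the six sectors spanned positively by $a_i$ and $a_{i+1}$. Asymptotic rays in $X$ do not move apart, so $\phi\circ\gamma_N$ and $\zeta_N$, suitably parametrised, are at a distance bounded independently of $N$. By Step 3, for large $N$ the loop $\zeta_N$ is null-homotopic outside any given bounded subset of $\widetilde K$.

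Now choose a point $q$ in the interior of one of the sectors, away from the edges of the tori and from the attaching curves of the cylinders. It has a neighbourhood in $\widetilde K$ which is a disc. As $\widetilde K$ is contractible,
\[ H_1(\widetilde K\smallsetminus\{q\})\cong H_2(\widetilde K,\widetilde K\smallsetminus\{q\})\cong\Z. \]
The six sectors lie over different tori, so for large $N$ the filling of $\zeta_N$ inside them covers $q$ exactly once. Hence $\zeta_N$ generates this group, and it is not null-homotopic in $\widetilde K\smallsetminus\{q\}$. This is a contradiction.
\end{proof}

\begin{thebibliography}{BDM}

\bibitem[AB]{AB} E. Alibegovi\'c and M. Bestvina. Limit groups are CAT(0). \emph{J. London Math. Soc. (2)} \textbf{74}(2006), 259--272.

\bibitem[And]{And} M. T. Anderson. The Dirichlet problem at infinity for manifolds of negative curvature. \emph{J. Differential Geom.} \textbf{18}(1983), 701--721.

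\bibitem[AHV]{AHV} N. Andrew, S. Hughes, and M. Valiunas. Outer automorphisms of HNN extensions of abelian groups. \emph{arXiv:2610.28750}.

\bibitem[BDM]{BDM} J. Behrstock, C. Dru\c tu, and L. Mosher. Thick metric spaces, relative hyperbolicity, and quasi-isometric rigidity. \emph{Math. Ann.} \textbf{344}(2009), 543--595.

\bibitem[Bri]{Bri} M. R. Bridson. Length functions, curvature and the dimension of discrete groups. \emph{Math. Res. Lett.} \textbf{8}(2001), 557--567.

\bibitem[BH]{BH} M. R. Bridson and A. Haefliger. \emph{Metric spaces of non-positive curvature}. Springer-Verlag, Berlin, 1999.

\bibitem[Cri]{Cri} J. Crisp. On the CAT(0) dimension of 2-dimensional Bestvina--Brady groups. \emph{Algebr. Geom. Topol.} \textbf{2}(2002), 921--936.

\bibitem[Cul]{Cul} M. Culler. Finite groups of outer automorphisms of a free group. \emph{Contemp. Math.} \textbf{33}(1984), 197--207.

\bibitem[DS]{DS} C. Dru\c tu and M. Sapir. Tree-graded spaces and asymptotic cones of groups. \emph{Topology} \textbf{44}(2005), 959--1058.

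\bibitem[Fug]{Fug} B. Fuglede. The Dirichlet problem for harmonic maps from Riemannian polyhedra to spaces of upper bounded curvature. \emph{Trans. Amer. Math. Soc.} \textbf{357}(2005), 757--792.

\bibitem[Ger]{Ger} S. M. Gersten. The automorphism group of a free group is not a CAT(0) group. \emph{Proc. Amer. Math. Soc.} \textbf{121}(1994), 999--1002.

\bibitem[Gui]{Gui} V. Guirardel. C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)} \textbf{38}(2005), 847--888.

\bibitem[HL]{HL} F. R. Harvey and H. B. Lawson. $p$-convexity, $p$-plurisubharmonicity and the Levi problem. \emph{Indiana Univ. Math. J.} \textbf{62}(2013), 149--169.

\bibitem[HK]{HK} S. Hensel and D. Kielak. Nielsen realisation by gluing: limit groups and free products. \emph{arXiv:1601.02187}.

\bibitem[HrK]{HrK} G. C. Hruska and B. Kleiner. Hadamard spaces with isolated flats. \emph{Geom. Topol.} \textbf{9}(2005), 1501--1538.

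\bibitem[HW]{HW} G. C. Hruska and D. T. Wise. Finiteness properties of cubulated groups. \emph{Compos. Math.} \textbf{150}(2014), 453--506.

\bibitem[Ker]{Ker} S. P. Kerckhoff. The Nielsen realization problem. \emph{Ann. of Math. (2)} \textbf{117}(1983), 235--265.

\bibitem[Khr]{Khr} D. G. Khramtsov. Finite groups of automorphisms of free groups. \emph{Mat. Zametki} \textbf{38}(1985), 386--392.

\bibitem[KS]{KS} N. J. Korevaar and R. M. Schoen. Sobolev spaces and harmonic maps for metric space targets. \emph{Comm. Anal. Geom.} \textbf{1}(1993), 561--659.

\bibitem[LS]{LS} A. Lytchak and S. Stadler. Conformal deformations of CAT(0) spaces. \emph{Math. Ann.} \textbf{373}(2019), 155--163; \emph{arXiv:1711.04507}.

\bibitem[LW]{LW} A. Lytchak and S. Wenger. Isoperimetric characterization of upper curvature bounds. \emph{Acta Math.} \textbf{221}(2018), 159--202; \emph{arXiv:1611.05261}.

\bibitem[OA1]{OA1} OpenAI. An Artin group with no geometric CAT(0) action. Preprint, 2026, \texttt{github.com/openai/math}.

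\bibitem[OA2]{OA2} OpenAI. A hyperbolic group with no geometric CAT(0) action. Preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[Sag]{Sag} M. Sageev. Codimension-1 subgroups and splittings of groups. \emph{J. Algebra} \textbf{189}(1997), 377--389.

\bibitem[Sis1]{Sis1} A. Sisto. On metric relative hyperbolicity. \emph{arXiv:1210.8081}.

\bibitem[Sis2]{Sis2} A. Sisto. Projections and relative hyperbolicity. \emph{Enseign. Math. (2)} \textbf{59}(2013), 165--181.

\bibitem[Zim]{Zim} B. Zimmermann. \"Uber Hom\"oomorphismen $n$-dimensionaler Henkelk\"orper und endliche Erweiterungen von Schottky-Gruppen. \emph{Comment. Math. Helv.} \textbf{56}(1981), 474--486.

\end{thebibliography}

\end{document}
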